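\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[The twelfth moment with exponent $25/13$]{The twelfth moment of Dirichlet $L$-functions\\ to prime power moduli: the exponent $25/13$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of a fixed odd prime. We show that the twelfth moment of the central values of Dirichlet $L$-functions modulo $q$ is $O(q^{2-1/13+\varepsilon})$. The exponent $2$ is due to Mili\'cevi\'c and White, and Miao and Zhang recently lowered it by $51/261961$. We treat the largest values by $p$-adic decoupling on a space of theta functions, and the remaining values by a large sieve with an additional average over integer matrices.
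\end{abstract}

\maketitle

\section{Introduction}

High moments measure how often the $L$-functions in a family can be large. The model result is Heath-Brown's bound \cite{HB}
\[ \int_0^T|\zeta(\tfrac12+it)|^{12}\,dt\ll_\varepsilon T^{2+\varepsilon}. \]
Its analogue for the characters to a single modulus $q$ is
\begin{equation}\label{old}
\sum_{\chi\bmod q}|L(\tfrac12,\chi)|^{12}\ll q^{2+\varepsilon}.
\end{equation}
Nunes \cite{Nu} established this for smooth square-free $q$. Mili\'cevi\'c and White \cite{MW} established it for powers $q$ of an odd prime $p$, with a constant polynomial in $p$.

The exponent $2$ was lowered only recently. De Faveri and Pandey \cite{DFP} obtained $2-520/445121$ for the zeta function. Miao and Zhang \cite{MZ} then obtained $2-51/261961=1.9998\ldots$ in \eqref{old}, for powers of a fixed odd prime. Our main result replaces this by $25/13=1.9230\ldots$.

\begin{thm}\label{main}
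Let $p$ be an odd prime. For every power $q$ of $p$,
\[ \sum_{\chi\bmod q}|L(\tfrac12,\chi)|^{12}\ll_{p,\varepsilon}q^{25/13+\varepsilon}. \]
\end{thm}

We derive Theorem~\ref{main} from two estimates for large values.

\begin{thm}\label{large}
Let $q$ be a power of an odd prime $p$, and let $R(V;q)$ be the set of primitive characters modulo $q$ with $|L(\frac12,\chi)|>V$. For every $V>0$,
\begin{align}
|R(V;q)|&\ll_{p,\varepsilon}q^{3+\varepsilon}V^{-20},\label{LV1}\\
|R(V;q)|&\ll_{p,\varepsilon}q^{8/5+\varepsilon}V^{-48/5}+q^{2+\varepsilon}V^{-64/5}.\label{LV2}
\end{align}
\end{thm}

The fourth moment gives $|R(V;q)|\ll q^{1+\varepsilon}V^{-4}$. Use this for $V\le q^{3/26}$, use \eqref{LV2} for $q^{3/26}\le V\le q^{7/52}$, and use \eqref{LV1} for $V\ge q^{7/52}$. In each range $V^{12}|R(V;q)|\ll q^{25/13+\varepsilon}$. Summing over dyadic $V$ and over the conductors dividing $q$ proves Theorem~\ref{main}.

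Switching from the fourth moment to \eqref{LV2} at $V=q^{5/44}$ likewise bounds the sixth moment by $q^{5/4-1/44+\varepsilon}$, where \cite{MZ} has the exponent $5/4-3/332$. At the classical threshold $V=q^{1/8}$, \eqref{LV2} gives $q^{2/5+\varepsilon}$, against $q^{1/2+\varepsilon}$ in \cite{MW} and $q^{23/48+\varepsilon}$ in \cite{MZ}.

We do not reach the exponent $1$ predicted by the Lindel\"of hypothesis. We also keep $p$ fixed, so that nothing is proved for prime moduli. A proof of the generalized Riemann hypothesis has recently been claimed (see the mention in \cite{claim}); if confirmed, it would give the exponent $1$. Our arguments use no information about zeros.

\smallskip
\textbf{Overview:}
For \eqref{LV1}, we place the character sums in a larger family which, on each residue class, is invariant under twisting by quartic phases of small conductor. Decoupling for the quartic moment curve, whose critical exponent is $20$, then passes from one residue class to the next smaller ones with almost no loss. Once the modulus of the classes reaches $q^{1/5}$, the sums become theta functions with a cubic phase, and the Weil representation supplies the same invariance. We stop at modulus $q^{1/3}$, where Weyl differencing applies. The use of cubic phases and modular substitutions goes back to Bombieri and Iwaniec \cite{BI}, and Bourgain \cite{Bo} introduced decoupling into their method.

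For \eqref{LV2}, let $\cR$ be a set of $R$ characters with values of size $V$. We open $|L(\frac12,\chi)|^2$ as a sum of $\chi(m/n)$, split it according to $m/n$ modulo $K\approx q/(RV^4)$, and reduce the resulting lattices. This is a $p$-adic counterpart of Jutila's method \cite{Ju}. Cauchy's inequality produces about $K^2$ bilinear forms over $\cR\times\cR$, indexed by integer matrices. Estimating them trivially recovers \eqref{old}. As in \cite{DFP,MZ}, a saving comes from a small non-linear term in their phases. We obtain a much larger saving by differencing in one variable and then applying the Hal\'asz--Montgomery argument to all the matrices at once (Proposition~\ref{products}). To prevent losses when $\cR$ has clusters, we weight Cauchy's inequality. The weight is controlled by Proposition~\ref{fourth}, an analogue of Iwaniec's bound \cite{Iw} for the fourth moment over many short intervals.

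\smallskip
\textbf{Notation:}
Implied constants may depend on $p$ and $\varepsilon$, and $q$ is a large power of $p$. We write $f\lle g$ for $f\ll q^\varepsilon g$, where $\varepsilon$ is arbitrarily small and may change from line to line. We put $e(x)=e^{2\pi ix}$, and extend this to $\Q_p$ through $\Q_p/\Z_p\subset\R/\Z$. Haar measure gives $\Z_p$ mass $1$, radii of $p$-adic balls are powers of $p$, and $\one_{r,M}$ is the indicator function of $r+M\Z_p$. The symbol $\E$ denotes an average.

\section{Preliminaries}

\subsection{Approximate functional equation}
By \cite[Theorem 5.3]{IK} and a dyadic partition of unity, $|L(\frac12,\chi)|\lle1+\max|S(\chi)|$ for primitive $\chi$. The maximum is over $O(\log q)$ sums
\begin{equation}\label{S}
S(\chi)=N^{-1/2}\sum_n\chi(n)w(n/N),\qquad 1\ll N\lle q^{1/2},
\end{equation}
in which $w$ is smooth, independent of $\chi$, supported in $[\frac12,2]$, and satisfies $w^{(i)}\ll_i1$. We fix one such sum. Orthogonality and the divisor bound give
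\begin{equation}\label{S4}
\sum_{\chi\bmod q}|S(\chi)|^4\lle q.
\end{equation}

\subsection{$p$-adically analytic phases}
By Postnikov's formula (see \cite[Lemma 2]{MW}), every $\chi$ modulo $q$ has a parameter $t_\chi\in\Z_p$, unique modulo $q/p$, with
\[ \chi(u)=e(t_\chi\log_p(u)/q)\qquad(u\in1+p\Z_p). \]
The map $\chi\mapsto t_\chi$ is a homomorphism onto $\Z/(q/p)\Z$. The character is primitive exactly when $t_\chi$ is a unit. For $p\mid G\mid q$, it is defined modulo $G$ exactly when $q/G$ divides $t_\chi$.

Let $\cO=y_0+p\Z_p\subset\Z_p$. An \emph{integral series} on $\cO$ is a power series in $y-y_0$ with coefficients in $\Z_p$. It is a \emph{unit series} if its constant term is a unit.

\begin{lem}\label{phase}
Let $f$ be analytic on $\cO$, and let $U$ be a unit series.
\begin{enumerate}
\item[(a)] If $f'=cU$, then $e(f)$ is constant on the balls of radius at most $1/|c|_p$, and has mean zero on all larger balls in $\cO$.
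\item[(b)] Let $f$ be integral, $f''$ a unit series, and $H\ge p^2$ a power of $p$. Then $\int_\cO e(f/H)$ vanishes unless $f'$ has a zero $y^*\in\cO$. In that case it equals $\epsilon H^{-1/2}e(f(y^*)/H)$, where $|\epsilon|=1$ and $\epsilon$ depends only on $H$ and on $f''$ modulo $p$.
\item[(c)] Let $f'=PU$, where $P=ay^2+by+c\in\Q_p[y]$. With $\|P\|=\max(|a|_p,|b|_p,|c|_p)$ and $\disc P=b^2-4ac$,
\[ \int_\cO e(f)\ll\min\big(\|P\|^{-1/3},|\disc P|_p^{-1/4}\big). \]
\end{enumerate}
\end{lem}

\begin{proof}
In (a), Taylor expansion gives $|f(y)-f(y')|_p=|c|_p|y-y'|_p$, since $p$ is odd. So $f$ maps a ball of radius $r$ uniformly onto a ball of radius $|c|_pr$. Part (b) is the usual stationary phase formula \cite[Lemma 4, Remarks 1 and 2]{MW}.

For (c), call $y$ good if $|P(y)|_p\ge p^2\max(1,|P'(y)|_p^{1/2},|a|_p^{1/3})$. After rescaling, (a) shows that $e(f)$ has mean zero on the ball of radius $p/|P(y)|_p$ about a good point. The integral is therefore at most the measure of the set of bad points. Since $P'^2=\disc P+4aP$, a bad point satisfies
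\[ |P(y)|_p\ll\Lambda:=\max(1,|\disc P|_p^{1/4},|a|_p^{1/3}),\qquad |P'(y)|_p\ll\Lambda^2. \]
In particular $\|P\|\ll\Lambda^3$ if a bad point exists. If $d$ is the distance from $y$ to the nearest root of $P$ in $\overline{\Q}_p$, then $|P(y)|_p\ge\max(|a|_pd^2,|\disc P|_p^{1/2}d)$. Hence the bad points have measure $O(1/\Lambda)$.
\end{proof}

\subsection{Mean values}
The next lemma is a case of the $p$-adic decoupling theorem for the moment curve, due to Johnsrude and Lin \cite[Theorem 6.1]{JL}. The real version is due to Bourgain, Demeter and Guth \cite{BDG}. For a power $P$ of $p$ and $c\in(\Z/P^5\Z)^4$, put
\[ e_c(u)=e\big((c_1u+c_2u^2+c_3u^3+c_4u^4)/P^5\big). \]

\begin{lem}\label{dec}
There is $C_P\ll P^\varepsilon$ such that, for all complex $a(u)$ indexed by $u\bmod P^5$,
\[ \E_c\Big|\sum_ua(u)e_c(u)\Big|^{20}\le C_P\bigg(\sum_{r\bmod P}\Big(\E_c\Big|\sum_{u\equiv r\bmod P}a(u)e_c(u)\Big|^{20}\Big)^{1/10}\bigg)^{10}. \]
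\end{lem}

We use it in a weighted form, in the spirit of refined decoupling \cite{GIOW}. Let $\Lambda$ be a linear functional on the locally constant functions on $\Z_p$, and let $M$ be a power of $p$. With the convention $0/0=0$, define
\[ \cN_M(\Lambda,f)=|\Lambda(f)|^{20}\Big(\sum_{r\bmod M}|\Lambda(f\one_{r,M})|^2\Big)^{-9}. \]
This is homogeneous of degree $2$. If $P^5\mid M$, replacing $f$ by $fe_c$ does not change the denominator. So Lemma~\ref{dec} and H\"older's inequality $(\sum x_r)^{10}\le(\sum s_r)^9\sum x_r^{10}s_r^{-9}$ give
\begin{equation}\label{step}
\E_c\,\cN_M(\Lambda,fe_c)\le C_P\sum_{r\bmod P}\E_c\,\cN_M(\Lambda,fe_c\one_{r,P})\qquad(P^5\mid M).
\end{equation}
With Cauchy's inequality in place of Lemma~\ref{dec}, we get
\begin{equation}\label{trivstep}
\cN_M(\Lambda,f)\le k^{10}\sum_{r\bmod k}\cN_M(\Lambda,f\one_{r,k})\qquad(k\mid M).
\end{equation}

We also need an elementary fourth moment.

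\begin{lem}\label{L4}
Let $H\mid q$ and $1\le X\lle H$. Let $n$ run over a set of integers in an interval of length $X$, let $n\mapsto r(n)\in\Z_p$ preserve $p$-adic distances, and let $c(n)\lle1$. Then
\[ \E_{\alpha,\beta\bmod H}\Big|\sum_nc(n)e\Big(\frac{\alpha r(n)+\beta r(n)^2}H\Big)\Big|^4\lle X^2. \]
\end{lem}

\begin{proof}
The congruences $r_1+r_2\equiv r_3+r_4$ and $r_1^2+r_2^2\equiv r_3^2+r_4^2$ modulo $H$ imply that $H\mid(n_1-n_3)(n_1-n_4)$. There are $\ll X\sum_{H_1H_2=H}(1+X/H_1)(1+X/H_2)\lle X^2$ such triples, and each leaves $\lle1$ choices of $n_2$.
\end{proof}

\section{The twentieth moment}

In this section we prove the following proposition, which gives \eqref{LV1}.

\begin{prop}\label{twenty}
The sum of $|S(\chi)|^{20}$ over the primitive characters modulo $q$ is $\lle q^3$.
\end{prop}

We fix $P\ge p^2$, depending on $p$ and $\varepsilon$, so large that $C_P\le P^\varepsilon$.

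\subsection{Theta functions with cubic phases}
Let $\mathbf G=\mathbb G_a^2\rtimes\SL_2$ be the group of area-preserving affine maps of the $(x,\xi)$-plane. Over a local field with additive character $\psi$, it acts projectively on Schwartz functions by the Schr\"odinger--Weil representation $\omega$:
\[
\begin{array}{ll}
(x,\xi)\mapsto(x+z,\xi)&\text{acts by }f\mapsto f(x-z),\\
(x,\xi)\mapsto(x,\xi+\alpha+2\beta x)&\text{acts by }f\mapsto\psi(\alpha x+\beta x^2)f(x),\\
(x,\xi)\mapsto(ax,\xi/a)&\text{acts by }D_af=|a|^{-1/2}f(x/a),\\
(x,\xi)\mapsto(x-2b\xi,\xi)&\text{acts by the Fourier multiplier }E_b\text{ with symbol }\psi(b\xi^2).
\end{array}
\]
We use the standard character of $\mathbb A/\Q$, with components $e(x)$ at $p$ and $e(-x)$ at infinity. Given Schwartz functions $w$ on $\R$ and $f$ on $\Q_p$, put
\[ \Theta_g(f)=\sum_{x\in\Q}\omega(g)\Big(w\otimes f\otimes\bigotimes_{\ell\ne p}\one_{\Z_\ell}\Big)(x)\qquad(g\in\mathbf G(\mathbb A)). \]
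Up to a unimodular scalar, the functional $\Theta_g$ depends only on the class of $g$ in $\mathcal X=\mathbf G(\Q)\backslash\mathbf G(\mathbb A)$; this is Poisson summation \cite{We}. The space $\mathcal X$ has an invariant probability measure. Parseval's identity on $(\mathbb A/\Q)^2$ gives
\begin{equation}\label{parseval}
\int_{\mathcal X}|\Theta_g(f)|^2\,dg=\|w\|_2^2\|f\|_2^2.
\end{equation}

For $|A|_p\ge1$, put $f_A(u)=\one_{\Z_p}(u)e(Au^3)$, and let $T$ be the least power of $p$ with $T^2\ge|A|_p$. We claim that
\begin{equation}\label{shear}
E_b(f_A\one_{r,M})=e(9bA^2u^4)\,f_A\one_{r,M}\qquad(b\in T^3\Z_p,\ M\mid T).
\end{equation}
It suffices to take $M=T$. On $r+T\Z_p$ the phase $Au^3$ is linear modulo $\Z_p$, so the Fourier transform of $f_A\one_{r,T}$ is supported in $3Ar^2+T^{-1}\Z_p$. On that set, and for $u\in r+T\Z_p$, we have $b\xi^2\equiv9bA^2r^4\equiv9bA^2u^4$ modulo $\Z_p$. This proves \eqref{shear}. Note that the coefficient $B=9bA^2$ takes every value with $|B|_p\le p^{-4}|A|_p^{1/2}$.

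\begin{lem}\label{cubic}
If $M^3\le|A|_p$, then $I(A,M):=\int_{\mathcal X}\cN_M(\Theta_g,f_A)\,dg\ll M^\varepsilon\|w\|_2^2$.
\end{lem}

\begin{proof}
For $M<P^5$, use \eqref{trivstep} with $k=M$ and \eqref{parseval}.

Let $M\ge P^5$. For each $c$, a single element of $\mathbf G(\Q_p)$ carries every $f_A\one_{r,M}$ to $e_cf_A\one_{r,M}$. Indeed, the cubic term of $e_c$ is produced by some $D_a$ with $a\equiv1\bmod M$, the quartic term by \eqref{shear}, and the other two terms by a multiplication operator. Thus the factor $e_c$ has no effect on the integral over $\mathcal X$ of any term in \eqref{step}, and
\[ I(A,M)\le C_P\sum_{r\bmod P}\int_{\mathcal X}\cN_M(\Theta_g,f_A\one_{r,P})\,dg. \]
Substitute $u=r+Pu'$. A translation, a dilation and multiplication by a quadratic phase turn $f_A\one_{r,P}$ into $P^{-1/2}f_{AP^3}$, and turn classes modulo $M$ into classes modulo $M/P$. Hence $I(A,M)\le C_PI(AP^3,M/P)$. The hypothesis is preserved, so we may iterate.
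\end{proof}

\subsection{A family of character sums}
Let $Q$ be the largest power of $p$ with $Q\le q^{1/3}$.

\begin{lem}\label{weyl}
For primitive $\chi$, and uniformly for $W$ in a bounded set of Schwartz functions,
\[ \frac1N\sum_{r\bmod Q}\Big|\sum_{n\equiv r\bmod Q}\chi(n)W(n/N)\Big|^2\lle1. \]
\end{lem}

\begin{proof}
This is Weyl differencing, as in \cite[\S3]{MW}. Expand the square. The diagonal contributes $O(1)$. For $0<|h|\lle N/Q$, the function $\chi(n+hQ)\bar\chi(n)$ has period $H=q/(Q(h,q))$, and $N\lle H$. By Lemma~\ref{phase}(b), its normalized Fourier coefficients are $O(H^{-1/2})$. Poisson summation bounds its smooth sum over $n$ by $\lle H^{1/2}$. The total is $\lle1+Q^{-1}(q/Q)^{1/2}\ll1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{twenty}]
For a Schwartz function $W$, put
\[ \Lambda^h(f)=h^{-1/2}\sum_{m\in\Z}W\Big(\frac{m+\mu}h\Big)e(\alpha m+\beta m^2)f(m). \]
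We always average over $\mu,\alpha,\beta\in[0,1]$. Define
\[ J_W(1)=\E\,\cN_Q\big(\Lambda^N,\chi(\,\cdot+z)\big),\qquad
J_W(k)=\E\,\cN_{Q/k}\Big(\Lambda^{N/k},e\big(\tfrac tq\log_p(1+ku/z)\big)\Big)\quad(p\mid k\mid Q). \]
The first average is also over primitive $\chi$ and $z\in\Z_p$, and the second over $t,z\in\Z_p^\times$.

\emph{Step 1: entering the family.}
Apply Sobolev's inequality to \eqref{S}, with $w$ replaced by
\[ e(\alpha'x+\beta'x^2)(D_aE_bw)(x+\mu'),\qquad \alpha',\beta',\mu',b\in[0,1],\quad a\in[1,2]. \]
Derivatives in these five parameters replace $w$ by bounded linear combinations of finitely many functions $\tilde w=x^iw^{(j)}$. By Lemma~\ref{weyl}, the twentieth power of each resulting sum is $\lle$ the corresponding $\cN_Q$.

In $J_W(1)$, keep only those $z$ with $z\equiv-i\bmod q$ for an integer $0\le i\le N$, and put $m=n+i$. Then $(\mu',\alpha',\beta')=((i+\mu)/N,N(\alpha+2\beta i),N^2\beta)$ covers $[0,1]^3$ with density $1/(qN^2)$, where $\alpha$ is taken modulo $1$. Therefore
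\begin{equation}\label{enter}
\sideset{}{^*}\sum_{\chi\bmod q}|S(\chi)|^{20}\lle q^2N^2\max_{\tilde w}\int_0^1\!\!\int_1^2J_{D_aE_b\tilde w}(1)\,da\,db.
\end{equation}

\emph{Step 2: descending to modulus $q^{1/5}$.}
Let $K$ be the least number of the form $pP^i$ with $K^5\ge p^8q$. Restricting to $m=r+Pm'$, with $0\le r<P$, replaces
\[ (h,\mu,\alpha,\beta,z)\quad\text{by}\quad\big(h/P,\ (r+\mu)/P,\ P\alpha+2Pr\beta,\ P^2\beta,\ z+kr\big) \]
and multiplies $\cN$ by $1/P$. So the $P$ restricted versions of $J_W(k)$ sum to $J_W(kP)$. The same computation and \eqref{trivstep} give $J_W(1)\ll J_W(pP^5)$.

Now let $pP^5\le k\le K$. The coefficient of $u^j$ in the phase of $J_W(k)$ is $\pm k^jtz^{-j}/(jq)$. The map $(t,z)\mapsto(tz^{-3},tz^{-4})$ is an automorphism of $(\Z_p^\times)^2$. The cubic and quartic terms of $e_c$ amount to translating $(tz^{-3},tz^{-4})$ by a fixed vector of norm at most $P^5k^4/q<1$, which preserves the measure. For $j\ge5$, this translation changes the coefficient of $u^j$ by at most $|j|_p^{-1}P^5k^{4-j}\le1$ in norm. All changes in the linear and quadratic terms are absorbed by $\alpha$ and $\beta$. So $e_c$ has no effect on the average of any term in \eqref{step}, and $J_W(k)\le C_PJ_W(kP)$. Hence
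\begin{equation}\label{descend}
J_W(1)\lle J_W(K).
\end{equation}

\emph{Step 3: passing to theta functions.}
Put $h=N/K$ and $M=Q/K$. For $k=K$, the terms of degree at least $5$ in the phase lie in $\Z_p$. Thus
\[ J_W(K)=\E\,\cN_M\big(\Lambda^h,e(Au^3+Bu^4)\big),\qquad (A,B)\text{ uniform in }\frac{K^3}{3q}\Z_p^\times\times\frac{K^4}q\Z_p^\times. \]
Here $M^3\le|A|_p$, $T\asymp K$, and $|A|_p^{1/2}\ll|B|_p\le p^{-4}|A|_p^{1/2}$.

We define a set $\mathcal B=\mathcal B_\infty\times\mathcal B_p\times\mathcal B'\subset\mathbf G(\mathbb A)$ as follows.
\begin{itemize}
\item $\mathcal B_\infty$ consists of the elements acting by $\tilde w\mapsto h^{-1/2}e(\alpha x+\beta x^2)(D_aE_b\tilde w)((x+\mu)/h)$, with the five parameters in the ranges above. In these coordinates Haar measure has density $\asymp h^2$.
\item $\mathcal B_p$ is the subgroup of $\mathbf G(\Z_p)$ in which $T^3$ divides the upper right entry of the linear part. Its measure is $\asymp T^{-3}$.
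\item $\mathcal B'$ is a fixed open subgroup of $\prod_{\ell\ne p}\mathbf G(\Z_\ell)$ which fixes $\bigotimes\one_{\Z_\ell}$ projectively.
\end{itemize}

By the Iwahori factorization, a random element of $\mathcal B_p$ acts on $f_{A_0}$ as $D_a$, then $E_b$, then a translation by $z$, with independent uniform $a\in\Z_p^\times$, $b\in T^3\Z_p$ and $z\in\Z_p$. The remaining factors act trivially on functions supported in $\Z_p$. By \eqref{shear}, it permutes the pieces modulo $M$, and up to a quadratic polynomial it produces the phase $Au^3+Bu^4$ with
\[ B=9bA_0^2a^{-6},\qquad A=A_0a^{-3}-4Bz. \]
Let $A_0$ run over the $O(1)$ classes of $\frac{K^3}{3q}\Z_p^\times$ modulo cubes of units. Then $(A,B)$ is uniform on a set which contains the one in $J_W(K)$ as a subset of relative measure $\gg1$. So the integral of $J_{D_aE_b\tilde w}(K)$ over $a$ and $b$ is $\ll\max_{A_0}\E_{g\in\mathcal B}\,\cN_M(\Theta_g,f_{A_0})$, where $\Theta_g$ is formed with $\tilde w$.

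Fix $g\in\mathcal B$. We count the $\gamma\in\mathbf G(\Q)$ with $\gamma g\in\mathcal B$. Such a $\gamma$ lies in $\mathbf G(\Z)$, and its linear part has the form
\[ \begin{pmatrix}1&0\\c'&1\end{pmatrix}\begin{pmatrix}a'&b'\\0&1/a'\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad c'\ll1,\quad a'\asymp1,\quad b'\ll h^2,\quad T^3\mid b', \]
with $c$ determined by $g$. Once $b'$ is chosen, integrality leaves $O(1)$ choices for $a'$, then for $c'$, and then for the translation part. So $\mathcal B\to\mathcal X$ has multiplicity $O(1+h^2/T^3)$. Lemma~\ref{cubic} now gives
\[ \E_{g\in\mathcal B}\,\cN_M(\Theta_g,f_{A_0})\lle\frac{T^3}{h^2}+1\lle\frac q{N^2}. \]
With \eqref{enter} and \eqref{descend}, this proves the proposition.
\end{proof}

\section{Short fourth moments and a large sieve}

\subsection{Lattices}\label{lattices}
Let $K\ge p$ divide $q$, and let $j$ run over integers representing the units modulo $K$. Let $g_j$ be a matrix of determinant $K$ whose columns are a reduced basis of the lattice $\{(m,n):m\equiv jn\bmod K\}$. Its first column $b_j$ is a shortest vector, so $|b_j|\ll K^{1/2}$. For $(m,n)=g_jv$, with $v=(v_1,v_2)$, we have
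\begin{equation}\label{forms}
n=\ell_j(v),\qquad m/n=j+K\ell'_j(v)/\ell_j(v),
\end{equation}
where the linear forms $\ell_j',\ell_j$ are the rows of a matrix in $\SL_2(\Z)$.

We will sum over $m,n\ll N$ with $p\nmid mn$. For each $j$ there are $O(N/|b_j|)$ terms with $v_2=0$. They occur only if $p\nmid b_j$, and then $b_j$ determines $j$. Summing over these $j$,
\begin{equation}\label{cusp}
\sum_j|b_j|^{-1}\ll K^{1/2},\qquad\sum_j|b_j|^{-2}\lle1.
\end{equation}

Sort the $j$ into $O(\log q)$ classes $\mathcal J$ by the dyadic size of $|b_j|$. To a class attach $N_1\asymp N/|b_j|$ and $N_2=N^2/(KN_1)\ll N_1$. The matrices $N^{-1}g_j\operatorname{diag}(N_1,N_2)$ then lie in a fixed compact subset of $\SL_2(\R)$.

A \emph{weight} is a smooth function on $\R^2$ with bounded support whose derivatives of order $i$ are $O_i(q^{i\varepsilon})$. If the $W_j$ are weights, Fourier inversion gives, up to a negligible error,
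\begin{equation}\label{separate}
W_j(g_jv/N)=\int_{|\zeta|\lle1}\epsilon_j(\zeta)\,W^\zeta(v_1/N_1,v_2/N_2)\,d\zeta\qquad(j\in\mathcal J).
\end{equation}
Here $\epsilon_j(\zeta)\ll1$, and the weights $W^\zeta$ do not depend on $j$.

For $j,j'\in\mathcal J$, write
\begin{equation}\label{gamma}
\gamma=g_jg_{j'}^{-1}=\frac1k\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad ad-bc=k^2,\qquad a,b,c,d\ll k,
\end{equation}
where $k\mid K$ is the exact denominator. Given $\gamma$, each of $j,j'$ determines the other. There are $O(1)$ matrices with $k=1$.

Suppose $k>1$. Modulo $p$, the non-zero matrix $k\gamma$ annihilates $(j',1)$ and its adjugate annihilates $(j,1)$, so $p\nmid abcd$. Put $D=ad$. By the divisor bound, each of the $O(k^2)$ values of $D$ arises from $\lle1$ matrices. The set $\mathcal U_\gamma=\{u:|cu+d|_p=1/k\}$ is parametrized by $s\in\Z_p^\times$ through
\begin{equation}\label{param}
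u=-\frac dc(1+ks),\qquad \gamma u=\frac{au+b}{cu+d}=\frac ac\Big(1+\frac k{Ds}\Big).
\end{equation}

\subsection{The fourth moment over many cosets}
For a single coset, the next bound corresponds to the prime power case of a theorem of Petrow and Young \cite{PY}.

\begin{prop}\label{fourth}
Let $K,L\in[p,q^{1/2}]$ be powers of $p$, and let $\mathcal S$ be a union of $M$ unit classes modulo $L$. Given weights $W_j$ indexed by $j\bmod K$, put
\[ T(\chi)=\frac1N\sum_{p\nmid mn}W_{m/n}(m/N,n/N)\chi(m/n). \]
Then $\sum_{t_\chi\in\mathcal S}|T(\chi)|^2\lle Mq/L+L^2$.
\end{prop}

\begin{proof}
By subdividing the classes, we may assume that $L\ge q^{1/4}$. Put $G=q/L$, and apply \S\ref{lattices} with modulus $G$, so that $N_1N_2=N^2/G\lle L$. Since $q\mid G^2$, \eqref{forms} gives $\chi(m/n)=\chi(j)e(t_\chi\ell_j'/(Lj\ell_j))$. By orthogonality of the characters modulo $G$, our sum is at most
\begin{equation}\label{orth}
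\frac G{N^2}\sum_{t\in\mathcal S\bmod L}\ \sum_{j\bmod G}\Big|\sum_{p\nmid\ell_j(v)}W_j(g_jv/N)\,e\Big(\frac{t\ell_j'(v)}{Lj\ell_j(v)}\Big)\Big|^2.
\end{equation}
The terms with $v_2=0$ contribute $\lle MG$, by \eqref{cusp}. For the others we fix a class $\mathcal J$, and by \eqref{separate} we may use a single weight $W(v_1/N_1,v_2/N_2)$.

Write $\ell_j(v)=l_1v_1+l_2v_2$. Up to a constant, $L$ times the phase in \eqref{orth} is
\begin{align}
&\frac{\xi v_2}{v_1+\kappa v_2},&&\text{with }\xi=-\frac t{jl_1^2},\quad\kappa=\frac{l_2}{l_1},&&\text{if }p\nmid l_1,\label{chart1}\\
&\frac{\xi v_1}{v_2+\kappa v_1},&&\text{with }\xi=\frac t{jl_2^2},\quad\kappa=\frac{l_1}{l_2},&&\text{if }p\mid l_1.\label{chart2}
\end{align}
We treat the two cases separately. In each, let $\Sigma(\xi,\kappa)$ be the resulting sum over $v$, and let $r(\xi,\kappa)$ count the pairs $(t,j)$ which give $(\xi,\kappa)$ modulo $L$. We shall prove that
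\begin{equation}\label{two}
\sum_{\xi,\kappa}|\Sigma(\xi,\kappa)|^4\lle(LN_1N_2)^2,\qquad\sum_{\xi,\kappa}r(\xi,\kappa)^2\lle MG+(MG/L)^2.
\end{equation}
Here $\xi$ is a unit, and $p\mid\kappa$ in case \eqref{chart2}. Cauchy's inequality then bounds \eqref{orth} by $\lle MG+L(MG)^{1/2}$, as required.

\emph{The first bound in \eqref{two}.}
Apply Poisson summation in $v_1$. This gives a factor $N_1/L$ and a dual variable $h\lle L/N_1$. Thus $hv_2\lle X:=LN_2/N_1\ll L$. The bound we want is $N_1^4X^2$.

In case \eqref{chart1}, the complete sum is $e(-hv_2\kappa/L)$ times the Kloosterman sum $S(h,\xi v_2;L)$. Fix $d=(v_2,L)$. Since $0<|v_2|\lle L^{1/2}$, we have $L/d\ge p^2$. The Kloosterman sum vanishes unless $(h,L)=d$, and then Lemma~\ref{phase}(b) evaluates it. With $n=hv_2/d^2$, the contribution of $d$ to $\Sigma$ is
\[ N_1\Big(\frac dL\Big)^{1/2}\sum_{\substack{|n|\lle X/d^2\\p\nmid n}}c(n)\sum_{y^2=\xi n}\epsilon(y)\,e\Big(\frac{2dy-d^2\kappa n}L\Big). \]
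The coefficients $c(n)\lle1$ are independent of $\xi$ and $\kappa$, and $\epsilon(y)$ depends only on $y\bmod p$. Fix $\xi,n,y$ modulo $p$, and write $\xi=\xi_0\zeta^2$ and $n=n_0r^2$ with $\zeta,r\in1+p\Z_p$. Then $y$ is a fixed unit times $\zeta r$. By positivity, extend $\zeta$ to $\Z_p$, and split into classes of $\zeta$ modulo $d$. Lemma~\ref{L4}, with $H=\max(1,L/d^2)$, bounds the fourth moment by
\[ \lle L^2\cdot N_1^4(d/L)^2\cdot(X/d^2)^2\le N_1^4X^2. \]

In case \eqref{chart2}, $v_2$ is a unit. With $n=-hv_2$, the complete sum is
\[ \sum_{x\bmod L}e\Big(\frac{\xi x/(1+\kappa x)-nx}L\Big). \]
Fix $d=(\kappa,L)\ge p$, and represent $\kappa$ so that $\kappa/d$ is a unit. The shift $x\mapsto x+L/d$ shows that the sum vanishes unless $n\equiv\xi\bmod d$. Fix their common class $n_0$, and write $n=n_0(1+dr)^2$ and $\xi=n_0(1+d\zeta)^2$. The only stationary point is given by $(1+\kappa x)^2=\xi/n$. By Lemma~\ref{phase}(b), or directly if $L/d\le p$, the sum equals
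\[ \epsilon\,(Ld)^{1/2}e\Big(\frac{\beta(r-\zeta)^2}{L/d}\Big),\qquad\beta=n_0d/\kappa, \]
where $\epsilon$ is unimodular and independent of $n$. The pair $(-2\beta\zeta,\beta)$ modulo $L/d$ determines $(\xi,\kappa)$. Apply Lemma~\ref{L4} with $H=L/d$ to the integers $(n-n_0)/d$. There are $\lle\min(d,X)$ non-empty classes $n_0$, so the fourth moment is
\[ \lle\min(d,X)\,N_1^4(1+X/d)^2\lle N_1^4X^2. \]
In the last step we used that $1\lle X$ whenever a non-zero $n$ occurs.

\emph{The second bound in \eqref{two}.}
Suppose that $(t,j)$ and $(t',j')$ give the same $(\xi,\kappa)$. Then $\ell_j$ and $\ell_{j'}$ are proportional modulo $L$. Hence $L$ divides the matrix $Gg_jg_{j'}^{-1}$, and $k\le G/L$ in \eqref{gamma}. The case $k=1$ gives $O(MG)$ solutions, since $t,j,\gamma$ determine $t',j'$.

Let $k>1$, and take $v=g_{j'}^{-1}(j',1)$. Then $\ell_{j'}(v)=1$, so $\ell_j(v)=(cj'+d)/k$ is a unit. Thus $u=j'$ has the form \eqref{param}, with $\ell_j(v)=-ds$ and $j\equiv\gamma u\bmod G$. Equality of the two values of $\xi$ means that $t/(j\ell_j(v)^2)\equiv t'/j'$, that is,
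\[ t's(Ds+k)+t(1+ks)\equiv0\pmod L. \]
By Hensel's lemma this has at most two solutions $s\bmod L$. So each triple $(t,t',\gamma)$ allows $O(G/(kL))$ values of $j'$. Summing over the $\lle k^2$ matrices and over $k\le G/L$ gives $\lle(MG/L)^2$.
\end{proof}

\subsection{A weighted large sieve}
Let $\cR$ be a set of $R$ primitive characters, and put $F=\sum_{\chi\in\cR}\chi$. For a matrix \eqref{gamma} with $k>1$, put $F_\gamma(u)=F(\gamma u)\one_{\mathcal U_\gamma}(u)$. This is a function on $(\Z/q\Z)^\times$. Norms in this subsection are taken with respect to counting measure.

\begin{prop}\label{sieve}
Let $K,L\in[p,q^{1/2}]$ be powers of $p$ with $KL^2\le q$. Suppose that the parameters $t_\chi$, $\chi\in\cR$, meet $M$ classes modulo $L$. Let $\cY$ be the union of the classes modulo $q/(KL)$ which they meet, and let $\Pi$ be the orthogonal projection onto the span of the characters with parameter in $\cY$. Then, with $\lambda=1+KM/L$,
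\[ \Big(\sum_{\chi\in\cR}|S(\chi)|^2\Big)^2\lle KR^2+\frac{qR}K+\frac1K\Big(\lambda qR\sum_\gamma\|\Pi F_\gamma\|^2\Big)^{1/2}. \]
The last sum is over the matrices \eqref{gamma} with $p\le k\le K$.
\end{prop}

\begin{proof}
\emph{Step 1: an inner product.}
We have
\[ \sum_{\chi\in\cR}|S(\chi)|^2=\frac1N\sum_{p\nmid mn}w(m/N)\overline{w(n/N)}F(m/n). \]
Apply \S\ref{lattices} with modulus $K$. By \eqref{cusp}, the terms with $v_2=0$ contribute $O(RK^{1/2})$.

Put $H=q/K$. By \eqref{forms}, the map $u_j:v\mapsto m/n$ is a bijection from
\[ \mathcal D_j=\{v\in\mathbb P^1(\Z/H\Z):p\nmid\ell_j(v)\} \]
onto the residues modulo $q$ which are congruent to $j$ modulo $K$. Let $\Psi_j=F\circ u_j$, extended by zero outside $\mathcal D_j$. Then $\sum_j\|\Psi_j\|^2\le qR$. By \eqref{separate}, the remaining terms contribute $\lle N^{-1}|\langle\Psi,\Phi\rangle|$, where
\[ \Psi=\sum_{j\in\mathcal J}\epsilon_j\Psi_j,\qquad\Phi(x)=\sum_{\substack{v\mapsto x\\v_2\ne0}}\overline{W(v_1/N_1,v_2/N_2)}\quad(x\in\mathbb P^1(\Z/H\Z)), \]
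for some class $\mathcal J$, some weight $W$, and some $|\epsilon_j|\le1$. Since $N_1N_2\lle H$ and $N_2\ll N_1$, the divisor bound applied to $v_1v_2'\equiv v_1'v_2\bmod H$ gives
\begin{equation}\label{Phi}
\|\Phi\|^2\lle N_1N_2=N^2/K.
\end{equation}

\emph{Step 2: commuting projections.}
Let $\mathcal S$ be the union of the $M$ classes modulo $L$. Let $P_j$ and $\Pi_j$ be the orthogonal projections onto the spans of the functions $\chi\circ u_j$ with $t_\chi\in\mathcal S$ and with $t_\chi\in\cY$, respectively. Both fix $\Psi_j$. We claim that every $P_j$ commutes with every $P_{j'}$ and every $\Pi_{j'}$.

On each class $\mathcal C\in\mathbb P^1(\Z/L\Z)$, fix an integral coordinate $z=v_1/v_2$ or $z=v_2/v_1$. For $\xi\bmod L$, let $\mathcal V(\mathcal C,\xi)$ be the space of functions supported on $\mathcal C$ which satisfy
\[ f(z+hH/L)=e(\xi h/L)f(z)\qquad(h\in\Z). \]
As $L^2\mid H$, these spaces give an orthogonal decomposition of $\ell^2(\mathbb P^1(\Z/H\Z))$. If $\mathcal C\subset\mathcal D_j$, then \eqref{forms} gives
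\[ u_j(z+hH/L)\equiv u_j(z)(1+chq/L)\pmod q, \]
with a unit $c$ depending only on $j$ and $\mathcal C$. Hence $\one_{\mathcal C}\cdot(\chi\circ u_j)\in\mathcal V(\mathcal C,ct_\chi)$.

The ranges of $P_j$ and $\Pi_j$ are stable under multiplication by $\psi\circ u_j$, for every character $\psi$ modulo $KL$. They are therefore stable under multiplication by each $\one_{\mathcal C}$, and so are spanned by vectors lying in single spaces $\mathcal V(\mathcal C,\xi)$. Thus $\Pi_j$ commutes with the projections onto these spaces. The $\chi\circ u_j$ span all functions on $\mathcal D_j$, so the range of $P_j$ is the full sum of the $\mathcal V(\mathcal C,\xi)$ with $\mathcal C\subset\mathcal D_j$ and $\xi\in c\mathcal S$. The claim follows.

\emph{Step 3: Cauchy's inequality.}
Put $\mathbf P=\sum_{j\in\mathcal J}P_j$ and $\Omega=(1+\mathbf P/\lambda)^{-1}$. By orthogonality,
\[ \langle\mathbf P\Phi,\Phi\rangle=\frac1{\varphi(q)}\sum_{t_\chi\in\mathcal S}\Big|\sum_{j\in\mathcal J}\langle\chi\circ u_j,\Phi\rangle\Big|^2. \]
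If we restore the terms with $v_2=0$, the inner sum becomes $NT(\chi)$, with $T$ as in Proposition~\ref{fourth}. By orthogonality modulo $K$ and \eqref{cusp}, restoring them costs $\lle N^2M/L$. Proposition~\ref{fourth} and \eqref{Phi} therefore give
\[ \langle\mathbf P\Phi,\Phi\rangle\lle\frac{N^2}q\Big(\frac{Mq}L+L^2\Big)\le\frac{\lambda N^2}K,\qquad\langle\Omega^{-1}\Phi,\Phi\rangle\lle\frac{N^2}K. \]
Consequently
\[ N^{-2}|\langle\Psi,\Phi\rangle|^2\lle\frac1K\langle\Omega\Psi,\Psi\rangle\le\frac1K\sum_{j,j'}|\langle\Omega\Psi_j,\Psi_{j'}\rangle|. \]

The pairs with $k=1$ contribute $O(qR)$ to the last sum. For the other pairs, Step 2 gives $\langle\Omega\Psi_j,\Psi_{j'}\rangle=\langle\Pi_{j'}\Psi_j,\Omega P_j\Psi_{j'}\rangle$. On the one hand,
\[ \sum_{j,j'}\|\Omega P_j\Psi_{j'}\|^2=\sum_{j'}\langle\Omega^2\mathbf P\Psi_{j'},\Psi_{j'}\rangle\le\lambda qR. \]
On the other hand, $\Psi_j=F_\gamma\circ u_{j'}$ on $\mathcal D_{j'}$, so $\|\Pi_{j'}\Psi_j\|=\|\one_{j',K}\,\Pi F_\gamma\|$. The pairs with a given $\gamma$ thus contribute at most $\|\Pi F_\gamma\|^2$ to $\sum\|\Pi_{j'}\Psi_j\|^2$. A final use of Cauchy's inequality completes the proof.
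\end{proof}

\section{Exponential sum estimates}

From now on $\cO=1+p\Z_p$, and all the parameters of $\cR$ lie in a single class $t_0\cO$. The map $t\mapsto\sqrt{t/t_0}$ is an isometry from this class onto $\cO$. We write $\xi_\chi$ for the image of $t_\chi$, and keep the name $\cY$ for the image of $\cY$.

Fix a power $k$ of $p$ with $p\le k\le q^{1/2}$. The letter $E$ will run over integers of size $O(k^2)$ which are squares in $\Z_p^\times$. For $\xi,\xi'\in\cO$, define $\varphi_{E,\xi,\xi'}$ on $\cO$, up to a constant, by
\begin{equation}\label{varphi}
\varphi_{E,\xi,\xi'}'(\eta)=\frac{4t_0k}q\int_{\xi'}^{\xi}\Big(E+k^2\Big(\frac{\zeta^2}{\eta^2}+\frac{\eta^2}{\zeta^2}\Big)\Big)^{-1/2}d\zeta.
\end{equation}
Here the integral means termwise integration of the power series, and a branch of the square root is fixed for each $E$. The right side is $k(\xi-\xi')/q$ times a unit series.

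\subsection{Evaluation of $\Pi F_\gamma$}

\begin{lem}\label{eval}
Let $\gamma$ be as in \eqref{gamma}, and put $E=2k^2-4D$. Then $\Pi F_\gamma=0$ unless $E$ is a square in $\Z_p^\times$. In that case
\[ \|\Pi F_\gamma\|^2\ll\frac qk\sum_{\chi,\chi'\in\cR}\Big|\int_\cY e\big(\varphi_{E,\xi_\chi,\xi_{\chi'}}(\eta)\big)\,d\eta\Big|. \]
\end{lem}

\begin{proof}
Let $\chi$ and $\psi$ have parameters $x,y\in t_0\cO$. By \eqref{param},
\[ \int_{\mathcal U_\gamma}\chi(\gamma u)\bar\psi(u)\,du=\frac{\chi(a/c)\bar\psi(-d/c)}k\int_{\Z_p^\times}e\Big(\frac{x\log_p(1+k/(Ds))-y\log_p(1+ks)}q\Big)ds. \]
The stationary points satisfy $Dys^2+k(x+y)s+x=0$. This equation has discriminant
\[ \Delta=xy\big(E+k^2(x/y+y/x)\big), \]
so there are two stationary points if $E$ is a square, and none otherwise. In the first case, Lemma~\ref{phase}(b) evaluates the last integral as $(k/q)^{1/2}\sum_\pm\epsilon_\pm e(\phi_\pm(x,y))$. Here $\phi_\pm$ are the critical values, and $\epsilon_\pm$ do not depend on $x$ or $y$.

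At a stationary point, $\partial_y\phi_\pm=-q^{-1}\log_p(1+ks)$. Implicit differentiation gives
\[ \partial_x\partial_y\phi_\pm=\frac k{q(2Dys+k(x+y))}=\pm\frac k{q\sqrt\Delta}. \]
Hence $\phi_\pm(t_0\xi^2,t_0\eta^2)-\phi_\pm(t_0\xi'^2,t_0\eta^2)=\pm\varphi_{E,\xi,\xi'}(\eta)$, up to a constant. By Parseval's identity,
\[ \|\Pi F_\gamma\|^2\ll\frac qk\sum_\pm\int_\cY\Big|\sum_{\chi\in\cR}\chi(a/c)e\big(\phi_\pm(t_\chi,t_0\eta^2)\big)\Big|^2d\eta. \]
Expanding the square proves the lemma.
\end{proof}

\subsection{Sums of products}
The next proposition shows that the functions $e(\varphi_{E,\xi,\xi'})$ are nearly orthogonal. The difficulty is that the difference of two phases may have a degenerate stationary point. We use the integrality of $E$ to show that this is rare.

\begin{prop}\label{products}
Let $\mathcal P$ be a multiset of at most $J$ pairs $(\xi,\xi')\in\cO^2$ with $|\xi-\xi'|_p=\upsilon>0$, where $pq\upsilon^3\le k^3$. Let $\sigma\ge1$ and $\beta>0$, and suppose that, for every $r$, each ball of radius $r$ contains the midpoints of at most $J(\sigma r+\beta)$ pairs. Put $B=q\upsilon/k^3$. Then, for all coefficients $|c_{E,\xi,\xi'}|\le1$,
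\[ \int_\cO\Big|\sum_E\sum_{(\xi,\xi')\in\mathcal P}c_{E,\xi,\xi'}\,e(\varphi_{E,\xi,\xi'})\Big|^2\lle\frac{J^2}B\Big(k^2+k^2(\sigma B)^{1/2}+(\sigma B)^{2/3}+k^2\beta B\Big). \]
\end{prop}

\begin{proof}
The bound is trivial if $k^2B\le p$, so assume $k^2B\ge p^2$.

\emph{Step 1: the inner products.}
To a pair attach $h=\xi-\xi'$ and $x=((\xi+\xi')/2)^2$, and put $y=\eta^2$. Expand the integrand in \eqref{varphi} about the midpoint. Its non-constant coefficients are divisible by $k^2$, and the odd terms integrate to zero. The terms of degree at least $2$ therefore change $\varphi$ by at most $pq\upsilon^3/k^3\le1$ in norm. So we may assume that
\[ \varphi'(\eta)=\frac{4t_0k}q\,hf^{-1/2},\qquad f=E+k^2(x/y+y/x). \]

Mark the data of a second phase by tildes, and let $I=\int_\cO e(\varphi-\tilde\varphi)$. If $f^{-1/2}-(\tilde h/h)\tilde f^{-1/2}$ is a unit series, then $I=0$ by Lemma~\ref{phase}(a). Otherwise $f^{-1/2}+(\tilde h/h)\tilde f^{-1/2}$ is a unit series. Rationalizing, we find that the $y$-derivative of $\varphi-\tilde\varphi$ is a unit series times $(k^3h/q)P(y)$. Here $|k^3h/q|_p=B$ and, with $\theta=h^2/\tilde h^2$,
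\[ P(y)=\alpha y^2+Zy+\alpha',\qquad\alpha=\frac1x-\frac\theta{\tilde x},\qquad Z=\frac{E-\theta\tilde E}{k^2},\qquad\alpha'=x-\theta\tilde x. \]
Put $r=\tilde x/x$ and $\varrho=|r-1|_p$. Then
\begin{equation}\label{alpha}
\max(|\alpha|_p,|\alpha'|_p)=\max(|1-\theta|_p,\varrho),\qquad\alpha\alpha'=(1-\theta)^2-\theta(r-1)^2/r.
\end{equation}
By Lemma~\ref{phase}(a), $I=0$ unless $|Z|_p\le\max(1,p/B)$. For two given elements of $\mathcal P$, this leaves $O(k^2(1+1/B))$ choices of $(E,\tilde E)$. This proves the proposition when $B\le1$.

Let $B>1$, and fix the first element of $\mathcal P$. It suffices to show that
\begin{equation}\label{goal}
\frac1{Jk^2}\sum_{(\tilde\xi,\tilde\xi')}\sum_{E,\tilde E}|I|\lle(\sigma/B)^{1/2}+k^{-2}(\sigma/B)^{1/3}+\beta.
\end{equation}
The pairs with $\varrho\le\max(\beta/\sigma,p^2/B)$ contribute $O(\beta+\min(1,\sigma/B))$, which is acceptable. Fix one of the $O(\log q)$ larger values of $\varrho$. It occurs for $O(J\mu)$ pairs, where $\mu=\min(1,\sigma\varrho)$. Lemma~\ref{phase}(c) gives
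\begin{equation}\label{Ibound}
I\ll\min\big((B\varrho)^{-1/3},B^{-1/2}|\disc P|_p^{-1/4}\big).
\end{equation}
So the terms with $|\disc P|_p\ge\varrho^2$ contribute $\ll\mu(B\varrho)^{-1/2}\le(\sigma/B)^{1/2}$ to \eqref{goal}.

\emph{Step 2: small discriminants.}
By \eqref{Ibound}, the remaining terms fall into $O(\log q)$ groups. In each group there is a power $\omega^2$ of $p$ such that
\begin{equation}\label{omega}
|\disc P|_p\le\omega^2<\varrho^2,\qquad I\ll(B\omega)^{-1/2}\ll(B\varrho)^{-1/3}.
\end{equation}
Put $\varpi=\|P\|\ge\varrho$. After scaling $P$ to have norm $1$, its reduction modulo $p$ has discriminant zero. If $I\ne0$, this reduction vanishes at $y=1$, by Lemma~\ref{phase}(a). It is then a multiple of $(y-1)^2$, so
\[ |\alpha|_p=|Z|_p=|\alpha'|_p=\varpi\le1. \]
We fix $\varpi$, at a cost of $O(\log q)$. There is $c\in\Z_p$ with $c^2=4\alpha\alpha'$, and \eqref{omega} says that, for one choice of sign,
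\begin{equation}\label{near}
|E-\theta\tilde E\mp ck^2|_p\le\delta k^{-2},\qquad\delta=\omega^2/\varpi<\omega.
\end{equation}
For given $(\tilde\xi,\tilde\xi')$, the solutions $(E,\tilde E)$ lie in two cosets of the lattice
\[ \{(a,b)\in\Z^2:|a-\theta b|_p\le\delta k^{-2}\}, \]
which has index $k^2/\delta$. If its shortest vector has length $T$, there are $O(1+k^2\delta+k^2/T)$ solutions. By \eqref{omega}, the first two terms contribute
\[ \ll\mu k^{-2}(B\varrho)^{-1/3}+\delta(B\omega)^{-1/2}\ll k^{-2}(\sigma/B)^{1/3}+B^{-1/2} \]
to \eqref{goal}. The third term matters only when $T\le k^2$.

\emph{Step 3: short lattice vectors.}
Fix a dyadic range for $T\le k^2$. We count the pairs $(\tilde\xi,\tilde\xi')$ in this range for which \eqref{near} has a solution. Let $(a,b)$ be a shortest vector. Then $b\ne0$, and $a$ is divisible by $d=|b|_p^{-1}$. For a solution of \eqref{near}, the number $m=(bE-a\tilde E)/k^2$ is an integer of size $O(T)$, and
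\[ |\theta-a/b|_p\le d\delta,\qquad|c\mp m/b|_p\le d\delta. \]
For each $d$ there are $O(T^3/d^2)$ triples $(a,b,m)$.

Since $|c|_p$ and $|1-\theta|_p$ are at most $\varpi$, \eqref{alpha} shows that the triple determines $(r-1)^2/r$ to within $\varpi d\delta=d\omega^2$. So two values $r,r'$ with the same triple satisfy $|r-r'|_p|r-1/r'|_p\le d\omega^2$. One of these two factors is at least $|r'-1/r'|_p=\varrho$. Hence $r$ lies in one of two balls of radius at most $d\omega^2/\varrho$. Summing over $d$, the number of pairs is $O(JT^3(\sigma\omega^2/\varrho+\beta))$. It is also $O(J\mu)$.

The contribution of this range of $T$ to \eqref{goal} is therefore
\[ \ll\frac{(B\omega)^{-1/2}}T\min\Big(\mu,T^3\Big(\frac{\sigma\omega^2}\varrho+\beta\Big)\Big)\le(B\omega)^{-1/2}\mu^{2/3}\Big(\frac{\sigma\omega^2}\varrho+\beta\Big)^{1/3}. \]
For the part involving $\sigma$, use $\mu^{2/3}\le(\sigma\varrho)^{1/6}$ and $\omega<\varrho$; this gives $(\sigma/B)^{1/2}$. For the part involving $\beta$, use $\mu^{2/3}\le(\sigma\varrho)^{1/3}$ and \eqref{omega}; this gives $(\beta\sigma/B)^{1/3}\le\beta+(\sigma/B)^{1/2}$. This proves \eqref{goal}.
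\end{proof}

\section{Proof of Theorem~\ref{large}}

Proposition~\ref{twenty} gives \eqref{LV1}. For \eqref{LV2}, it suffices to bound the size $R$ of a set $\cR$ of primitive characters with $|S(\chi)|\ge V$. We may assume that $1\le V\le q^{1/6}$, since smaller $V$ are trivial and larger $V$ are excluded by Proposition~\ref{twenty}.

\subsection{Choice of parameters}
Let $\nu(r)$ be the largest number of $\chi\in\cR$ whose parameters lie in a ball of radius $r$. Then $\nu$ is non-decreasing, $\nu(pr)\le p\nu(r)$, and $\nu(r)\ge rR$ for $r\le1$. At the cost of a factor $q^\varepsilon$ in $R$, we may assume that all parameters lie in one class modulo $p$, and that
\begin{equation}\label{regular}
\text{a ball of radius $r$ which contains one parameter contains $\gg q^{-\varepsilon}\nu(r)$ of them.}
\end{equation}
To arrange this, take $O(1/\varepsilon)$ radii with consecutive ratios at most $q^\varepsilon$. Going from the smallest radius to the largest, keep only the balls whose counts lie in the dyadic range that accounts for the most characters.

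Fix a small $\delta>0$, and take $\varepsilon$ much smaller than $\delta$. Since $q/V^6\ge1$, we may assume that
\begin{equation}\label{assume}
R\ge q^{2\delta}(q/V^6)^{4/3}.
\end{equation}
Let $K$ be the least power of $p$ exceeding $q^{1+\delta}/(RV^4)$, a quantity which is at least $1$ by \eqref{S4}. Put $X=q^{1+\delta}K/V^8$. From \eqref{assume},
\begin{equation}\label{sizes}
K\ll q^{-1/3-\delta}V^4\le q^{1/3-\delta},\qquad X\le q^{-1/3-\delta}KR\le R.
\end{equation}

Let $\rho_0$ be the least radius with $\rho_0\ge(K/q)^{1/2}$ and $\nu(\rho_0)\ge X$. By \eqref{sizes}, $\rho_0\le1/p$. Put $\tau_0=K/(q\rho_0)$. Among all radii $\tau,\rho$ with
\[ \tau_0\le\tau\le\rho\le\rho_0,\qquad\rho\tau=K/q, \]
choose a pair which maximizes $\nu(\rho)\nu(\tau)$. Then
\begin{equation}\label{max}
X\nu(\tau_0)\le\nu(\rho)\nu(\tau),\qquad\nu(\upsilon)\,\nu\big(K/(q\upsilon)\big)\le\nu(\rho)\nu(\tau)\quad(\tau_0\le\upsilon\le\rho_0).
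\end{equation}

We apply Proposition~\ref{sieve} with $L=1/\rho$. The set $\cY$ is a union of balls of radius $\tau$. By \eqref{regular}, its measure is $\lle\tau R/\nu(\tau)$, and $M\lle R/\nu(\rho)$. If $KM\le L$, then Proposition~\ref{fourth} with $T(\chi)=|S(\chi)|^2$ gives $RV^4\lle q/K$, contrary to the choice of $K$. Hence
\begin{equation}\label{lambda}
\lambda\lle K\rho R/\nu(\rho).
\end{equation}

\subsection{The sum over matrices}
Put $Y=qX/(KR)$ and $\mathcal E=K^2+KY^{1/2}+Y^{2/3}+XY/R$. We claim that
\begin{equation}\label{claim}
\sum_\gamma\|\Pi F_\gamma\|^2\lle q\tau R^2\nu(\rho)\Big(\frac KX+\Big(\frac{\mathcal E}R\Big)^{1/2}\Big).
\end{equation}
Fix $k$ and apply Lemma~\ref{eval}, recalling that each $E$ arises from $\lle1$ matrices. Sort the pairs $(\chi,\chi')$ by the distance $\upsilon=|\xi_\chi-\xi_{\chi'}|_p$.

If $\upsilon>\rho k/K$, the integral over each ball of radius $\tau$ vanishes, by Lemma~\ref{phase}(a). The pairs with $\upsilon\le p^2\tau_0$ are estimated trivially. By \eqref{max}, they contribute
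\[ \lle\frac qk\cdot k^2\cdot R\nu(\tau_0)\cdot\frac{\tau R}{\nu(\tau)}\le q\tau R^2\nu(\rho)\frac KX. \]

There remain $O(\log q)$ distances with $p^2\tau_0<\upsilon\le\rho k/K$. If one exists, then $\rho_0/p>(K/q)^{1/2}$, so the minimality of $\rho_0$ gives $\rho_0R\le\nu(\rho_0)<pX$. With \eqref{sizes}, this yields $pq\upsilon^3\le k^3$. Proposition~\ref{products} therefore applies to the pairs at distance $\upsilon$, with
\[ J=R\nu(\upsil)\big|_{\upsil=\upsilon},\qquad\beta=\frac{\nu(\rho_0)}R\ll\frac XR,\qquad\sigma=\frac\beta{\rho_0}\ge1, \]
that is, with $J=R\nu(\upsilon)$. Moreover $k^2B\le k^2\sigma B\le\beta q/K\ll Y$, so the bound in that proposition is $\lle J^2\mathcal E/B$.

By Lemma~\ref{phase}(a), each function $e(\varphi)$ in question is constant on balls of radius
\[ \upsilon^*=\frac k{q\upsilon}=\frac1{k^2B},\qquad\tau\le\upsilon^*\le\rho_0. \]
So we may replace the indicator function of $\cY$ by its average $g$ over these balls. By \eqref{regular},
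\[ \int_\cO g^2\le\sup g\cdot\int_\cO g\lle\frac{\tau\nu(\upsilon^*)}{\upsilon^*\nu(\tau)}\cdot\frac{\tau R}{\nu(\tau)}. \]
Remove the absolute values in Lemma~\ref{eval} by inserting unimodular coefficients, and apply Cauchy's inequality in $\eta$. The pairs at distance $\upsilon$ contribute
\[ \lle\frac qk\Big(\frac{\tau^2R\,\nu(\upsilon^*)}{\upsilon^*\nu(\tau)^2}\cdot\frac{R^2\nu(\upsilon)^2\mathcal E}B\Big)^{1/2}=q\tau R^2\,\frac{\nu(\upsilon)\nu(\upsilon^*)^{1/2}}{\nu(\tau)}\Big(\frac{\mathcal E}R\Big)^{1/2}. \]
As $\upsilon^*\le K/(q\upsilon)$, \eqref{max} gives $\nu(\upsilon)\nu(\upsilon^*)^{1/2}\le\nu(\rho)\nu(\tau)$. This proves \eqref{claim}.

\subsection{Conclusion}
Inserting \eqref{lambda} and \eqref{claim} in Proposition~\ref{sieve}, and using $\rho\tau=K/q$, we obtain
\[ V^4\lle K+\frac q{KR}+\Big(\frac{qK}X\Big)^{1/2}+\Big(\frac{q^2\mathcal E}R\Big)^{1/4}. \]
By \eqref{sizes} and the definitions of $K$ and $X$, the first three terms are $O(q^{-\delta/2}V^4)$. Therefore $RV^{16}\lle q^2\mathcal E$. Up to factors $q^{O(\delta)}$,
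\[ K=\frac q{RV^4},\qquad X=\frac{q^2}{RV^{12}},\qquad Y=\frac{q^2}{RV^8}. \]
Taking the four terms of $\mathcal E$ in turn, we find that
\[ R\ll q^{O(\delta)}\Big((q/V^6)^{4/3}+(q/V^6)^{8/5}+q^2V^{-64/5}+(q/V^6)^{3/2}\Big). \]
The second term dominates the first and the last, because $q/V^6\ge1$. As $\delta$ is arbitrary, \eqref{LV2} follows. This completes the proof of Theorem~\ref{large}, and with it Theorem~\ref{main}. \qed

\end{document}
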